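\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\def\bbR{\mathbb R}
\def\cM{\mathcal M}
\def\cG{\mathcal G}
\def\bG{\mathbf G}
\def\bbE{\mathbb E}

\begin{document}

\title{Maximal convolution with measures on flat curves in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The maximal operator formed from the dilates of a curve in $\bbR^d$ with nonnegative curvatures, weighted by $(\kappa_1\cdots\kappa_{d-1})^{1/d}$, is shown to be bounded on $L^p$ for $p>d$. The curve may be arbitrarily flat, and the bound depends only on its size and total curvatures.
\end{abstract}

\maketitle

\section{Introduction}

Fix $d\ge2$ and $y_0\in\bbR^d$, and consider the curves
\begin{equation}\label{simple}
\gamma(s)=y_0+\Big(s,\frac{s^2}{2},\dots,\frac{s^{d-1}}{(d-1)!},\phi(s)\Big),\qquad 0\le s\le1,
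\end{equation}
with $\phi\in C^d$ and $\phi^{(d)}\ge0$. Convolution with affine arclength on such curves was studied by Oberlin \cite{O1}, \cite{O2}, and later by Dendrinos and Stovall \cite{DS}. In their theorems a power of $\phi^{(d)}$ makes up for flatness so completely that the bounds hold uniformly over large classes of functions $\phi$. Our subject is the same phenomenon for the supremum over all dilates,
\[
\cM_\sigma f(x)=\sup_{t>0}\int_0^1|f(x-t\gamma(s))|\,\phi^{(d)}(s)^\sigma\,ds .
\]
(The functions $f$ in our theorems are continuous with compact support.) For smooth curves which are nowhere flat, the answer was recently completed by Gan, Oh, and Shin \cite{GOS}.

\begin{theorem}\label{known}
If $\gamma$ is a $C^\infty$ curve on a compact interval and $\det(\gamma',\dots,\gamma^{(d)})$ does not vanish, then $f\mapsto\sup_{t>0}\int|f(x-t\gamma(s))|\,ds$ is bounded on $L^p(\bbR^d)$ for $p>d$.
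\end{theorem}

\noindent The case $d=2$ is due to Bourgain \cite{B}, the case $d=3$ is in \cite{BGHS} and \cite{KLO1}, following \cite{PS}, and the case $d=4$ is in \cite{GMO}. Set beside the convolution theorems, Theorem \ref{known} suggests two problems:

\noindent(i) what remains true if the determinant vanishes, perhaps to infinite order or on a complicated set, and

\noindent(ii) is there a weight which gives the whole range $p>d$ with a constant independent of the curve?

\noindent We answer both, with no assumption of finite type, monotonicity, or log-concavity.

\begin{theorem}\label{thmsimple}
Let $\gamma$ be as in \eqref{simple}, with $|y_0|\le1$ and $|\phi^{(j)}|\le1$ for $0\le j\le d-1$. Then, for $p>d$,
\[
\|\cM_{1/d}f\|_p\le C(d,p)\,\|f\|_p .
\]
\end{theorem}

The same is true when all the curvatures are allowed to degenerate. Say that $\gamma:[0,\ell]\to\bbR^d$ has curvatures $\kappa_1,\dots,\kappa_{d-1}\in L^1$ if there is an absolutely continuous orthonormal frame $V_1,\dots,V_d$ with $\gamma'=V_1$ and $V_j'=-\kappa_{j-1}V_{j-1}+\kappa_jV_{j+1}$, where $\kappa_0=\kappa_d=0$.

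\begin{theorem}\label{thmfrenet}
Suppose $\gamma$ lies in the unit ball and has nonnegative curvatures. Then, for $p>d$,
\[
\Big\|\sup_{t>0}\int_0^\ell|f(x-t\gamma(s))|\,(\kappa_1\cdots\kappa_{d-1})^{1/d}ds\Big\|_p
\le C(d,p)\Big(1+\ell+\sum_j\int_0^\ell\kappa_j\Big)\|f\|_p .
\]
\end{theorem}

\begin{theorem}\label{thmweights}
Let $\gamma$ be as in Theorem \ref{thmsimple}. If $0<\sigma\le1/d$ and $p>1/\sigma$, then $\|\cM_\sigma f\|_p\le C(d,p,\sigma)\|f\|_p$. If $(\phi^{(d)})^{-a}$ is integrable for some $a>0$, then the unweighted operator $\cM_0$ is bounded on $L^p$ for $p>d+1/a$.
\end{theorem}

\noindent Some remarks are in order.

\noindent(a) The range $p>d$ is optimal even for the moment curve (see \cite{KLO2}). The weight is also forced. Take $y_0=e_d$, and evaluate $\cM_\sigma f(x)$ for $1\le x_d\le2$ using $t=x_d$. If $\phi=rs^d/d!$ and $f$ is adapted to a $1\times\dots\times1\times r$ box, the norm of $\cM_\sigma$ is $\gtrsim r^{\sigma-1/p}$. If $\phi^{(d)}$ is a bump of height $1/r$ on $[0,r]$ and $f$ is adapted to an $r\times\dots\times r^{d-1}\times r^{d-1}$ box, the norm is $\gtrsim r^{1-\sigma-(d-1)/p}$. So a uniform bound requires $1/p\le\sigma\le1-(d-1)/p$, and only $\sigma=1/d$ serves for all $p>d$.

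\noindent(b) For affine arclength, Theorem \ref{thmweights} gives a uniform bound when $p>d(d+1)/2$. By (a) this is sharp apart from the endpoint.

\noindent(c) Damping a maximal operator by curvature goes back to Sogge and Stein \cite{SS}. In the plane, curves of finite type were treated by Iosevich \cite{I}, and flat curves by Marletta \cite{M} under hypotheses on the way the curvature vanishes. Results for finite type curves in $\bbR^d$ are in \cite{KLO2}. Theorem \ref{thmfrenet} covers every $C^2$ convex plane curve in the unit disc with one constant, and appears to be new already there. It also contains Theorem \ref{known}, for curves which are only $C^d$.

\noindent(d) Our measures have no uniform Fourier decay, as the example $\phi^{(d)}=(1+\cos Ns)/2$ shows. The proof uses neither Theorem \ref{known} nor the decoupling theorem for the moment curve, but several of its devices are borrowed. Localizing a cone so that it resembles a cylinder comes from \cite{PS}. The $L^{2q}$ orthogonality is a rough version of that in \cite{GGPRY}. Its weighted iteration is in the spirit of refined decoupling \cite{GIOW}, and decoupling is used to prove Kakeya-type estimates in \cite{GGW}. No novelty is claimed for these devices in the smooth nondegenerate case.

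\noindent(e) We do not treat $p=d$, off-diagonal estimates, or curvatures which change sign infinitely often.

The theorems are proved in \S2, assuming three lemmas which are established in \S3.

\section{Proofs of Theorems}

\noindent{\bf Proof of Theorems \ref{thmsimple} and \ref{thmfrenet}.}
\begin{proof}
We first pass to a normal form. Let $\cG$ be the class of Lipschitz curves $\gamma:[0,1]\to\bbR^d$ with $|\gamma(0)|\le1$ for which there are Lipschitz maps $G_1,\dots,G_d$ and measurable functions $a_j>0$, with $a_1+\dots+a_d\le1$, such that
\begin{equation}\label{ode}
\gamma'=a_1G_1,\qquad G_j'=a_{j+1}G_{j+1}\ \ (j<d),\qquad G_d'=0,\qquad G_j(0)=e_j .
\end{equation}
The matrix with columns $G_j(s)$ is unitriangular with entries bounded by $1$. Put
\[
d\mu_j=a_j\,ds,\qquad d\mu=(a_1\cdots a_d)^{1/d}ds,\qquad
\cM f(x)=\sup_{t>0}\int|f(x-t\gamma(s))|\,d\mu(s).
\]
It suffices to prove that
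\begin{equation}\label{main}
\|\cM f\|_p\le C(d,p)\|f\|_p\qquad(\gamma\in\cG,\ p>d).
\end{equation}

Indeed, a curve \eqref{simple} satisfies the differential equations in \eqref{ode} with $G_j=\gamma^{(j)}$ and $a_j=1$ for $j<d$, and with $G_d=e_d$, $a_d=\phi^{(d)}$. In Theorem \ref{thmfrenet}, cut $\gamma$ into arcs on which $\int(1+\sum\kappa_j)$ is a small dimensional constant, and on each arc use the initial frame as coordinates. Let $G_j$ be the vector in the span of $V_1,\dots,V_j$ whose first $j$ coordinates are $0,\dots,0,1$. Then $G_j'$ lies in the span of $V_1,\dots,V_{j+1}$ and its first $j$ coordinates vanish. So \eqref{ode} holds, with $a_1\approx1$ and
\[
a_{j+1}=\kappa_j\,\langle G_j,V_j\rangle/\langle G_{j+1},V_{j+1}\rangle\approx\kappa_j .
\]
In both cases, subdivision and bounded linear changes of variable give $\sum\int a_j<1$, $G_j(0)=e_j$, and $|\gamma(0)|\le1$. Adding a small constant to each $a_j$ is harmless by Fatou's lemma. Finally, we reparametrize so that $\sum a_j$ is constant, which does not change $\mu$.

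We will use the following form of Rolle's theorem.

\smallskip
\noindent(R) \emph{Suppose $h_0$ is constant and $h_j'=\pm b_jh_{j-1}$ for $1\le j\le n$, where $b_j>0$ are integrable. Then $h_n$ vanishes identically or has at most $n$ zeros, an interior zero without change of sign being counted twice.}
\smallskip

\noindent This follows by induction, since $h_{n-1}$ vanishes between any two zeros of $h_n$ and at each zero counted twice. In particular, a curve in $\cG$ meets a hyperplane at most $d$ times.

Fix $0<\epsilon<1$. Since $\mu([0,1])\le1$, \eqref{main} follows by interpolation from
\begin{equation}\label{weak}
|\{\cM f>\alpha\}|\le C(d,\epsilon)\,\alpha^{-d-2\epsilon}|E|,\qquad f=\chi_E,\quad 0<\alpha\le1/2,
\end{equation}
where $E$ is a finite union of half-open dyadic cubes. The plan is to discretize at scales which are powers of $\alpha$, where a small loss can be afforded. Finer scales are removed by comparing $\gamma$ with a curve which is not flat.

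Let $A=(8/\alpha)^d$. Let $S$ be the closed set of $s\in[0,1]$ such that $\mu_j(I)\ge|I|/A$ for all $j$ and all relatively open intervals $I\ni s$. If an interval $I$ violates this inequality, then $\mu(I)\le A^{-1/d}|I|$ by H\"older's inequality. A finite cover by intervals has a subcover of overlap at most two, so
\begin{equation}\label{discard}
\mu([0,1]\setminus S)\le\alpha/4 .
\end{equation}
We may assume that $S$ is not empty.

\begin{lemma}\label{modify}
There is $\tilde\gamma\in\cG$ with coefficients $\tilde a_j\ge1/B$, where $B=C A^{C}$ and $C=C(d)$, such that $\tilde\gamma=\gamma$ and $\tilde a_j=a_j$ almost everywhere on $S$. Moreover, $\tilde\mu_j(I)=\mu_j(I)$ whenever the endpoints of $I$ lie in $S$.
\end{lemma}

For $\lambda=1,2,4,\dots$, let $\Pi_\lambda$ be the usual Littlewood--Paley operators. Their multipliers are supported where $\lambda/2\le|\xi|\le2\lambda$ (where $|\xi|\le2$ if $\lambda=1$), and $\sum_{\lambda'\le\lambda}\Pi_{\lambda'}$ is the identity on frequencies $|\xi|\le\lambda$.

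\begin{lemma}\label{decay}
There are $C$ and $0<c<1$, depending only on $d$, with the following property. If $\gamma\in\cG$ has all $a_j\ge1/B$, if $I$ is an interval, and if $|g|\le1$, then
\[
\int\sup_{1\le t\le2}\Big|\int_I\Pi_\lambda g(x-t\gamma(s))\,d\mu_1(s)\Big|^{2d}dx\le CB^C\lambda^{-c}\|\Pi_\lambda g\|_2^2 .
\]
\end{lemma}

We now split $E$ according to its density. Put $\rho_1=(\alpha/8)^d/2$ and $\rho_{j+1}=\alpha^{-\epsilon}\rho_j$. Let $j_*$ be the first index with $\rho_{j_*}\ge1$, so that $j_*\le C(d,\epsilon)$. Put $\delta_0=1$, and let $\delta_{j+1}$ be the largest power of $2$ not exceeding $(\alpha\delta_j/B)^{C_*}$, where $C_*=C_*(d)$ is chosen below. Then
\begin{equation}\label{deltas}
\delta_j\ge\alpha^{C(d,\epsilon)}\qquad(j\le j_*).
\end{equation}
Let $\bbE^r$ denote averaging over dyadic cubes of side $r$. For $k\in\mathbb Z$ and $0\le j<j_*$, let $\Omega_{kj}$ be the set of $y$ for which $j$ is the least nonnegative index with $\bbE^{2^k\delta_{j+1}}f(y)\le\rho_{j+1}$. This set is a union of dyadic cubes of side $2^k\delta_{j+1}$. With $f_{kj}=f\chi_{\Omega_{kj}}$ we have
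\[
f=\sum_jf_{kj},\qquad \bbE^{2^k\delta_{j+1}}f_{kj}\le\rho_{j+1}.
\]
If $j\ge1$, then $\Omega_{kj}$ is covered by dyadic cubes of side $2^k\delta_j$ contained in
\[
E_j=\{\sup_r\bbE^rf>\rho_j\},\qquad |E_j|\le|E|/\rho_j .
\]
It is important that $E_j$ does not depend on $k$.

Let $J$ be a dyadic interval of length $\delta_j$ which meets $S$, and let $J^S$ be the closed convex hull of $J\cap S$. For $2^k\le t\le2^{k+1}$, Lemma \ref{modify} gives
\begin{equation}\label{compare}
\int_{J\cap S}f_{kj}(x-t\gamma)\,d\mu_1\le\int_{J^S}f_{kj}(x-t\tilde\gamma)\,d\tilde\mu_1\le\rho_{j+1}\mu_1(J)+R_{kjJ}(x),
\end{equation}
where
\[
R_{kjJ}(x)=\sup_{2^k\le t\le2^{k+1}}\Big|\int_{J^S}\big(f_{kj}-\bbE^{2^k\delta_{j+1}}f_{kj}\big)(x-t\tilde\gamma)\,d\tilde\mu_1\Big| .
\]

To estimate $R_{kjJ}$, write $\Delta^r=\bbE^{r/2}-\bbE^r$. The function in parentheses is the finite sum of $g_r=\chi_{\Omega_{kj}}\Delta^rf$ over dyadic $r\le2^k\delta_{j+1}$. We have $|g_r|\le1$, and $g_r$ has mean zero on dyadic cubes of side $r$. Hence
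\[
\|\Pi_\lambda g_r\|_2\lesssim\min(1,\lambda r)\|\Delta^rf\|_2 .
\]
The series $\sum_\lambda\Pi_\lambda g_r$ converges boundedly off finitely many hyperplanes, so it may be integrated along $\tilde\gamma$. Apply Lemma \ref{decay} and sum in $\lambda$. For $k=0$, this bounds the $L^{2d}$ norm of the contribution of $g_r$ by a constant times $(B^Cr^c\|\Delta^rf\|_2^2)^{1/(2d)}$. Dilation and H\"older's inequality in $r$ then give
\[
\sum_k\|R_{kjJ}\|_{2d}^{2d}\lesssim B^C\sum_k\sum_{r\le2^k\delta_{j+1}}(2^{-k}r)^{c/2}\|\Delta^rf\|_2^2\lesssim B^C\delta_{j+1}^{c/2}|E| .
\]
Let $X$ be the union, over all $k$, $j$, and $J$, of the sets $\{R_{kjJ}>\rho_1\delta_j/A\}$. There are at most $1/\delta_j$ intervals $J$ for each $j$. So if $C_*$ is large, Chebyshev's inequality gives $|X|\le C(d,\epsilon)|E|$.

Suppose $x\notin X$. Since $\mu_1(J)\ge\delta_j/A$, the right side of \eqref{compare} is at most $2\rho_{j+1}\mu_1(J)$. H\"older's inequality yields
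\begin{equation}\label{holder}
\int_{J\cap S}f_{kj}(x-t\gamma)\,d\mu\le(2\rho_{j+1})^{1/d}\prod_{i=1}^d\mu_i(J)^{1/d}.
\end{equation}
For $j=0$ this is at most $\alpha/8$. For $j\ge1$, let $\nu_j$ be the measure which spreads the mass $\prod_i\mu_i(J)^{1/d}$ uniformly over each dyadic $J$ of length $\delta_j$. Fix a function $W\approx(1+|y|)^{-d-1}$ with integral $1$ whose Fourier transform is supported in the unit ball, and put $W_\lambda(y)=\lambda^dW(\lambda y)$. Define
\[
N_j(x)=\sup_k\sup_{2^k\le t\le2^{k+1}}\int\big(\chi_{E_j}*W_{2^{-k}/\delta_j}\big)(x-t\gamma(s))\,d\nu_j(s).
\]
The left side of \eqref{holder} vanishes unless $x-t\gamma(J)$ meets a cube of side $2^k\delta_j$ contained in $E_j$. In that case the integrand defining $N_j$ is $\gtrsim1$ throughout $J$. Recalling \eqref{discard}, we obtain
\begin{equation}\label{pointwise}
\cM f(x)\le\frac\alpha2+C\sum_{1\le j<j_*}\rho_{j+1}^{1/d}N_j(x)\qquad(x\notin X).
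\end{equation}

\begin{lemma}\label{coarse}
Let $\gamma\in\cG$, let $\lambda\ge1$ be dyadic, and let $\nu$ be a measure on $[0,1]$ with
\begin{equation}\label{knapp}
\nu(I)^d\le\mu_1(I)\cdots\mu_d(I)\quad\text{for all dyadic $I$ with }|I|\ge1/\lambda .
\end{equation}
If $|g|\le1$ and $\hat g$ is supported where $|\xi|\le\lambda$, then for every $\epsilon'>0$
\[
\int\sup_{1\le t\le2}\Big(\int|g(x-t\gamma(s))|\,d\nu(s)\Big)^ddx\le C(d,\epsilon')\,\lambda^{\epsilon'}\|g\|_2^2 .
\]
\end{lemma}

\noindent By H\"older's inequality, $\nu_j$ satisfies \eqref{knapp} with $\lambda=1/\delta_j$. Write
\[
\chi_{E_j}*W_{2^{-k}\lambda}=\chi_{E_j}*W_{2^{-k}}+g_k .
\]
The contribution of the first term to $N_j$ is controlled by the Hardy--Littlewood maximal function of $\chi_{E_j}$. Also $|g_k|\le1$. Since $|1-\hat W(\xi)|\lesssim|\xi|^{1/2}$, Plancherel's theorem gives $\sum_k\|g_k\|_2^2\lesssim(1+\log\lambda)|E_j|$. Apply a dilate of Lemma \ref{coarse} to each $g_k$ and sum in $k$. By \eqref{deltas} we can choose $\epsilon'=\epsilon'(d,\epsilon)$ so that the result is
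\[
\rho_{j+1}\|N_j\|_d^d\lesssim\alpha^{-\epsilon}\rho_{j+1}|E_j|\le\alpha^{-2\epsilon}|E| .
\]
Together with \eqref{pointwise} and the bound for $|X|$, this proves \eqref{weak}.
\end{proof}

\noindent{\bf Proof of Theorem \ref{thmweights}.}
\begin{proof}
The part of the curve where $\phi^{(d)}\ge1$ is controlled by $\cM_{1/d}$. For $k\ge0$, let $S_k=\{2^{-k-1}\le\phi^{(d)}<2^{-k}\}$, and take $d<p_0<p$. By Theorem \ref{thmsimple}, the maximal operator for $\chi_{S_k}ds$ has norm $O(2^{k/d})$ on $L^{p_0}$. Its norm on $L^\infty$ is at most $|S_k|$. So its norm on $L^p$ is
\[
O\big(2^{kp_0/(dp)}|S_k|^{1-p_0/p}\big).
\]
For the first assertion multiply by $2^{-k\sigma}$, and for the second use $|S_k|\lesssim2^{-ka}$. In each case the sum over $k$ converges when $p_0$ is close to $d$.
\end{proof}

\section{Proofs of lemmas}

In $\bbR^{d+1}$ put $\bG_0=(\gamma,1)$ and $\bG_j=(G_j,0)$, so that $\bG_{j-1}'=a_j\bG_j$.

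\medskip
\noindent{\bf Proof of Lemma \ref{modify}.}
\begin{proof}
The matrix $\Phi$ with columns $\bG_0,\dots,\bG_d$ satisfies $\Phi'=\Phi\sum a_jX_j$, where the only nonzero entry of $X_j$ is a $1$ in position $(j,j-1)$. For $I=[s,s']$ put $\Phi_I=\Phi(s)^{-1}\Phi(s')$. This matrix is lower unitriangular, and its $(j,j-1)$ entry is $\mu_j(I)$. Its minors are nonnegative, since it is a limit of products of matrices $\exp(cX_j)$ with $c\ge0$.

It is enough to find, on each component $I$ of $[0,1]\setminus S$, coefficients with $\tilde a_j\ge1/B$ and $\sum\tilde a_j\le1$ which produce the same $\Phi_I$. For then the function which equals $\Phi$ on $S$ and solves the new equation on each component is Lipschitz, and it solves the new equation almost everywhere. (Note that $a_j\ge1/A$ almost everywhere on $S$.)

Rescaling $I$ conjugates $\Phi_I$ by a diagonal matrix, so we may take $I=[0,1]$. One endpoint belongs to $S$, say $0$; the other case is similar. With $r_n=(2A)^{-n}$ we have
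\[
\mu_j([r_{n+1},r_n])\ge r_n/A-r_{n+1}=r_{n+1}.
\]
Call a minor nontrivial if its ordered row indices are at least the corresponding column indices. One can pass from the rows of such a minor to its columns by at most $(d+1)^2$ moves, each replacing one index $j$ by $j-1$. For any interval $I'$, the minor of $\Phi_{I'}$ corresponding to a single move is $\mu_j(I')$, and the principal minors are $1$. By the Cauchy--Binet formula, $\Phi_I$ therefore lies in the compact set $\mathcal K_A$ of lower unitriangular matrices whose entries are in $[0,1]$ and whose nontrivial minors are at least $(2A)^{-C}$. Here $C=C(d)$ is an integer.

Let $n=d(d+1)/2$. There are indices $j_1,\dots,j_n$ such that $(t_k)\mapsto\prod_k\exp(t_kX_{j_k})$ is a diffeomorphism of $(0,\infty)^n$ onto the lower unitriangular matrices with positive nontrivial minors; see \cite{BFZ}. Add a small positive multiple of $\sum X_j$ to each exponent. The implicit function theorem and compactness show that, for some finite $B_0$, every matrix in $\mathcal K_A$ has the form
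\[
\prod_{k=1}^n\exp\Big(\sum_jc_{kj}X_j\Big),\qquad B_0^{-1}\le c_{kj}\le B_0 .
\]
The infimum of such $B_0$ is a semialgebraic function of $A$, so it has at most polynomial growth \cite[\S2.6]{BCR}.

Represent $\Phi_I$ in this way, and divide $I$ into $n$ intervals with lengths proportional to $\sum_jc_{kj}$. On the $k$th interval let $\tilde a_j$ be the constant with integral $c_{kj}$. These coefficients produce $\Phi_I$. Their sum is constant and equal to $\sum_j\mu_j(I)\in[1/A,1]$. Hence $\tilde a_j\ge(dAB_0^2)^{-1}$.
\end{proof}

The other two lemmas have a common source. For a measurable family $f=(f_s)$ of functions on $\bbR^d$, put
\[
Tf(x,t)=\int f_s(x-t\gamma(s))\,d\nu(s),
\]
and write $F^*(x)=\sup_{1\le t\le2}|F(x,t)|$. Suppose that $|f_s|\le1$ and $|\hat f_s|\le\varrho$, with $\varrho\in L^2$ independent of $s$. If each $\hat f_s$ is supported where $|\xi|\le2\lambda$, then the inequality
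\begin{equation}\label{sob}
F^*(x)^2\le\int_1^2\big(|F|^2+2|F||\partial_tF|\big)\,dt
\end{equation}
and Plancherel's theorem give the trivial bounds
\begin{equation}\label{trivial}
\|(Tf)^*\|_2\lesssim\lambda^{1/2}\nu([0,1])\|\varrho\|_2,\qquad \|(Tf)^*\|_\infty\le\nu([0,1]).
\end{equation}

\begin{lemma}\label{key}
Let $\gamma\in\cG$, let $\nu$ satisfy \eqref{knapp}, and let $\epsilon>0$. Suppose that $|f_s|\le1$, that $|\hat f_s|\le\varrho$, and that $\hat f_s$ is supported where $\lambda/2\le|\xi|\le2\lambda$. Then the following hold, with constants depending only on $d$ and $\epsilon$.

\noindent{\rm(a)} $Tf$ is the sum of a function $F_0$ with $\|F_0^*\|_d^d\lesssim\|\varrho\|_2^2$ and $O(\lambda^\epsilon)$ functions $F$, each satisfying
\[
\int(F^*)^{2d-2}(H^*)^{2-d}dx\lesssim\lambda^\epsilon\|\varrho\|_2^2 .
\]
Here $H=T(|f_s|*k_s)$ for some $k_s\ge0$, depending on $F$, with $\int k_s\lesssim1$.

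\noindent{\rm(b)} Suppose also that all $a_j\ge\lambda^{-1/(16d)}$ and that $|\xi\cdot G_1(s)|\le2\lambda^{3/4}$ on the support of $\hat f_s$. Then
\[
\|(Tf)^*\|_{2d}^{2d}\lesssim\lambda^{\epsilon-1/(16d)}\|\varrho\|_2^2 .
\]
\end{lemma}

\noindent{\bf Proof of Lemma \ref{decay}.}
\begin{proof}
The measure $\nu=B^{-1}\chi_I\mu_1$ satisfies \eqref{knapp}. If $\lambda\le B^{16d}$, use \eqref{trivial}. Otherwise, let $\psi$ be a smooth function supported in $[-2,2]$ and equal to $1$ on $[-1,1]$. Let $f_s$ be obtained from $\Pi_\lambda g$ by applying the multiplier $\psi(\lambda^{-3/4}\xi\cdot G_1(s))$. Then $|f_s|\lesssim1$, and Lemma \ref{key}(b) handles the contribution of $f_s$.

What remains is $O(1)$ pointwise, and is obtained from $\Pi_\lambda g$ by the multiplier
\[
m(\xi,t)=\int_Ie^{-it\xi\cdot\gamma}\big(1-\psi(\lambda^{-3/4}u)\big)\,d\mu_1,\qquad u=\xi\cdot G_1(s).
\]
We have $d(\xi\cdot\gamma)=u\,d\mu_1$. By (R), $u$ is monotone on each of at most $d$ intervals, so $(1-\psi(\lambda^{-3/4}u))/u$ has supremum and variation $O(\lambda^{-3/4})$. Integration by parts gives $|m|\lesssim\lambda^{-3/4}$ and $|\partial_tm|\lesssim\lambda^{1/4}$. By \eqref{sob}, the corresponding maximal function has $L^2$ norm $O(\lambda^{-1/4}\|\Pi_\lambda g\|_2)$, which suffices.
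\end{proof}

\noindent{\bf Proof of Lemma \ref{coarse}.}
\begin{proof}
Let $g^\sharp=|g|*W_\lambda$. Then $|g|\lesssim g^\sharp\le1$ and $\|g^\sharp\|_2\le\|g\|_2$, and the spectrum of $g^\sharp$ lies where $|\xi|\le\lambda$. Put
\[
N=\sup\|(T(g^\sharp*k_s))^*\|_d^d ,
\]
the supremum being over all measurable families $(k_s)$ of positive measures of mass at most $1$. By \eqref{trivial}, $N$ is finite. It is enough to bound $N$.

Decompose $g^\sharp*k_s=\sum_{\lambda'\le\lambda}\Pi_{\lambda'}(g^\sharp*k_s)$. Use \eqref{trivial} for $\lambda'=1$, and apply Lemma \ref{key}(a) to the other terms, with $\varrho=|\widehat{g^\sharp}|$. Each resulting $H$ is at most a constant times $T(g^\sharp*k_s')$ for another admissible family $(k'_s)$. Thus $\|H^*\|_d^d\lesssim N$. With $\vartheta=d/(2d-2)$, H\"older's inequality gives
\[
\int(F^*)^d\le\Big(\int(F^*)^{2d-2}(H^*)^{2-d}\Big)^\vartheta\Big(\int(H^*)^d\Big)^{1-\vartheta}
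\lesssim(\lambda^\epsilon\|g\|_2^2)^\vartheta N^{1-\vartheta}.
\]
Adding the pieces, we find that
\[
N\lesssim\lambda^{C\epsilon}\big(\|g\|_2^2+\|g\|_2^{2\vartheta}N^{1-\vartheta}\big).
\]
Since $\vartheta>1/2$, it follows that $N\lesssim\lambda^{2C\epsilon}\|g\|_2^2$.
\end{proof}

\noindent{\bf Proof of Lemma \ref{key}.}
\begin{proof}
Let $L$ be a large integer, let $K$ be the largest power of $2$ with $K^L\le\lambda$, and put
\[
\theta=K^{-\sqrt L},\qquad \eta=\theta^{d+1}.
\]
Implicit constants may depend on $d$ and $L$, while exponents denoted by $C$ depend only on $d$. By \eqref{trivial} we may assume that $\lambda$ is large. All losses will be $O(K^{C\sqrt L})=O(\lambda^{C/\sqrt L})$, which is acceptable when $L$ is large in terms of $\epsilon$.

\medskip
\noindent\emph{Step 1: decomposition in $s$.} For $0\le i\le L$, the intervals of level $i$ are the dyadic intervals of length $K^{-i}$. Let $F_0$ be the contribution of those intervals $J$ of level $L$ for which some $\mu_j(J)<\lambda^{-2d}$. By \eqref{knapp} their total $\nu$-measure is at most $1/\lambda$, so \eqref{trivial} gives the bound for $F_0$. In case (b) there are no such intervals.

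For each remaining $s$, let $M_{ij}$ be the least power of $2$ which is at least $\mu_j(J)$, where $J$ is the interval of level $i$ containing $s$. There are $O((\log\lambda)^{d(L+1)})$ possible arrays $(M_{ij})$. Fix one, let $\Sigma$ be the corresponding set of $s$, and call an interval \emph{active} if it meets $\Sigma$. Put
\[
P_{ij}=M_{i1}\cdots M_{ij},\qquad P_{i0}=1,\qquad D_{ij}=M_{ij}/M_{i+1,j}\ge1,
\]
\[
n_i=\min(K,D_{i1},\dots,D_{id}),\qquad \nu_*=P_{Ld}^{1/d}.
\]
Note that $M_{ij}\le K^{-i}$, so $\nu_*\le K^{-L}$. An active interval $J$ of level $i$ has at most $2n_i$ active children. Hence, by \eqref{knapp},
\begin{equation}\label{mass}
\nu(J\cap\Sigma)\lesssim\nu_*\,n_i\cdots n_{L-1}.
\end{equation}

\medskip
\noindent\emph{Step 2: decomposition in frequency.} For $u\in\bbR^d$ define
\[
\Lambda_i(u)=1+\sum_{j=1}^dP_{ij}|u_j|,\qquad U_j(u)=\min_{0\le i\le L}\Lambda_i(u)/P_{ij}.
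\]
If $|u_j'-u_j|\le cU_j(u)$ for all $j$, then $|\Lambda_i(u')-\Lambda_i(u)|\le cd\,\Lambda_i(u)$ for all $i$. So the $U_j$ are slowly varying. By \cite[Theorem 1.4.10]{H}, there is a partition of unity by functions $\beta$ supported in boundedly overlapping boxes
\[
\{u:|u_j-u_j^0|\le\eta U_j(u^0)\ \text{for all }j\},
\]
with $|\partial^\alpha\beta|\lesssim_\alpha\prod_j(\eta U_j(u^0))^{-\alpha_j}$. For $|u|\lesssim\lambda$ we have $\max(1,|u_j|)\le U_j(u)\le\lambda^C$. Sorting by the dyadic sizes of the $U_j$ shows that $O(\eta^{-d}(\log\lambda)^d)$ boxes meet this region.

Put $u(\xi,s)=(\xi\cdot G_1(s),\dots,\xi\cdot G_d(s))$, so that $|u(\xi,s)|\approx|\xi|$. Fix a box which contains $u(\xi,s)$ for some $s$ and some $\xi$ in the support of $\hat f_s$; the other boxes contribute nothing. Write $\Lambda_i=\Lambda_i(u^0)$ and $U_j=U_j(u^0)$. Then
\begin{equation}\label{ends}
\Lambda_0\gtrsim P_{0d}\lambda,\qquad\Lambda_L\lesssim1 .
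\end{equation}
Define $b_s$ by $\hat b_s(\xi)=\beta(u(\xi,s))$. Then $|b_s|\lesssim w_s$, where
\[
w_s\Big(\sum_jc_jG_j(s)\Big)=\prod_{j=1}^d\eta U_j(1+\eta U_j|c_j|)^{-2}.
\]
With $\pi_s(x,t)=x-t\gamma(s)$, define functions on $\bbR^{d+1}$ by
\[
F_J=\int_{J\cap\Sigma}(f_s*b_s)\circ\pi_s\,d\nu(s),\qquad
H_J=\int_{J\cap\Sigma}(|f_s|*W_\lambda*w_s)\circ\pi_s\,d\nu(s).
\]
Since $|f_s|\lesssim|f_s|*W_\lambda$, we have
\begin{equation}\label{FH}
|F_J|\lesssim H_J\lesssim\nu(J\cap\Sigma).
\end{equation}
The functions $F=F_{[0,1]}$ are the pieces in (a). We will estimate them using $H=H_{[0,1]}$, which is at most $T(|f_s|*W_\lambda*w_s)$.

\medskip
\noindent\emph{Step 3: the order of a level.} Put $\Lambda_{i0}=1$ and $\Lambda_{ij}=P_{ij}|u_j^0|$ for $j\ge1$. For $0\le i<L$, let $m_i$ be the least $j\in\{0,\dots,d\}$ which maximizes $\Lambda_{ij}$. If $j<j'$, the ratio $\Lambda_{ij'}/\Lambda_{ij}$ is divided by $\prod_{j<l\le j'}D_{il}\ge n_i$ when $i$ increases by one. In particular, $m_i$ is nonincreasing. Also
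\[
\Lambda_i\lesssim\Lambda_{i+1}\prod_{j\le m_i}D_{ij}.
\]
Since $\nu_*^d=P_{0d}\prod_{i,j}D_{ij}^{-1}$, it follows from \eqref{ends} that
\begin{equation}\label{account}
\nu_*^d\lesssim\lambda^{-1}\prod_in_i^{m_i-d}.
\end{equation}

Call a level $i$ with $m_i\ge1$ \emph{regular} if
\[
\Lambda_{ij}\le\eta\Lambda_{im_i}\ \text{ for all }j\ne m_i,\qquad D_{ij}\le1/\theta\ \text{ for all }j,
\]
and \emph{irregular} otherwise. Then
\begin{equation}\label{irregular}
\prod_{i\ \mathrm{irregular}}n_i\le K^{C\sqrt L}.
\end{equation}
Indeed, $\prod_iD_{ij}\le\lambda^{2d}$, so the second condition fails at no more than $C\sqrt L$ levels. If the first fails, some ratio $\Lambda_{ij'}/\Lambda_{ij}$ lies in $[\eta,1/\eta]$. For given $j<j'$ this happens on a run of consecutive levels, over which the product of the $n_i$ is at most $K\eta^{-2}$.

\medskip
\noindent\emph{Step 4: orthogonality at a regular level.} Fix a regular level $i$, put $m=m_i$, and let $J$ be an active interval of level $i$ with left endpoint $s_0$. Number its active children $J_1,J_2,\dots$ from left to right. The functions $\bar a_j=a_j/M_{ij}$ satisfy
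\begin{equation}\label{children}
\int_J\bar a_j\le1,\qquad\int_{J_l}\bar a_j\ge\theta/2 .
\end{equation}
For $\zeta\in\bbR^{d+1}$ and $0\le j\le d$, put
\[
v_j(\zeta,s)=\frac{P_{ij}\,\zeta\cdot\bG_j(s)}{P_{im}u_m^0},\qquad\text{so that}\qquad\partial_sv_{j-1}=\bar a_jv_j,\quad \partial_sv_d=0 .
\]
By \eqref{children}, the frames $(P_{ij}\bG_j(s))_j$, $s\in J$, are related to one another by bounded unitriangular matrices.

The spectrum of $(f_s*b_s)\circ\pi_s$ consists of points $\zeta=(\xi,\tau)$ with $\zeta\cdot\bG_0(s)=0$ and $u(\xi,s)$ in our box. Since $P_{ij}U_j\le\Lambda_i\approx\Lambda_{im}$ and the level is regular, such points satisfy
\begin{equation}\label{spectrum}
v_m(\zeta,s)=1+O(\eta),\qquad v_j(\zeta,s)=O(\eta)\quad(j\ne m).
\end{equation}
It follows from \eqref{spectrum} that $v_m(\zeta,\cdot)=1+O(\eta)$ throughout $J$.

Let $h=(h_0,\dots,h_{m-1})$ solve the adjoint system $h_0'=0$, $h_j'=-\bar a_jh_{j-1}$ on $J$, with $|h(s_0)|=1$. Then $|h|\lesssim1$ on $J$, and $\partial_s\sum_{j<m}h_jv_j=h_{m-1}\bar a_mv_m$. So \eqref{spectrum} implies
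\begin{equation}\label{dual}
\sum_{j<m}h_j(s_0)v_j(\zeta,s_0)=-\int_{s_0}^sh_{m-1}\bar a_m+O(\eta).
\end{equation}
The left side is linear in $\zeta$ and does not involve $s$. We draw two conclusions.

First, suppose $m\ge2$ and take $h=(0,\dots,0,1)$. The left side of \eqref{dual} then depends only on $\xi$. By \eqref{children}:

\smallskip
\noindent(O1) \emph{If $m\ge2$ and $\xi$ is given, then $O(1)$ children of $J$ contain a point $s\in\Sigma$ with $\beta(u(\xi,s))\ne0$.}
\smallskip

The second conclusion is the following.

\smallskip
\noindent(O2) \emph{Let $1\le q\le m$. Let $s_1\le\dots\le s_q$ and $s_1'\le\dots\le s_q'$ be points of $\bar J$. Suppose that the pairs $(\zeta_k,s_k)$ and $(\zeta_k',s_k')$ satisfy \eqref{spectrum} and that $\sum\zeta_k=\sum\zeta_k'$. Then, for each $k$, fewer than $2^m$ active children lie between $s_k$ and $s_k'$.}
\smallskip

\noindent To prove this, consider
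\[
n(s)=\#\{k:s_k>s\}-\#\{k:s_k'>s\}.
\]
Both sets are final segments of $\{1,\dots,q\}$. Hence $n\ge1$ on each interval $(s_k',s_k)$, $n\le-1$ on each interval $(s_k,s_k')$, and $n=0$ almost everywhere else. So $n$ has $r\le q-1\le m-1$ changes of sign. The solutions $h$ with $h_j=0$ for $j<m-1-r$ form a space of dimension $r+1$. Choose a normalized one for which $h_{m-1}$ vanishes at $r$ points marking these changes of sign. By (R), $h_{m-1}$ changes sign at exactly those points, so we may assume $nh_{m-1}\ge0$. Adding the identities \eqref{dual} gives
\[
\int_J|n|\,|h_{m-1}|\,\bar a_m\lesssim\eta .
\]

Suppose that $2^m$ active children lie between $s_k$ and $s_k'$. By \eqref{children}, each contains a point where $|h_{m-1}|\lesssim\eta/\theta$. Using alternate children, we get $2^{m-1}$ such points, any two of them separated by an active child. Group them in consecutive pairs. By \eqref{children} and the mean value theorem, between the members of each pair is a point where $|h_{m-2}|\lesssim\eta/\theta^2$. These $2^{m-2}$ new points are again separated by active children. Continuing, we see that each $h_j$ is $O(\eta\theta^{-m})$ at some point of $J$. Now $h_0$ is constant, so integrating the system shows that $|h|\lesssim\eta\theta^{-m}\le\theta$ on all of $J$. This contradicts $|h(s_0)|=1$ and proves (O2).

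\medskip
\noindent\emph{Step 5: one step of the iteration.} With $\omega(t)=(1+|t|)^{-2}$ and the convention $0/0=0$, put
\[
\Psi_q(J)=\int_{\bbR^{d+1}}|F_J|^{2q}H_J^{1-q}\,\omega(t)\,dx\,dt .
\]
Let $J$ be active of level $i$, with active children $J_l$. Since $H_J=\sum_lH_{J_l}$, H\"older's inequality gives
\begin{equation}\label{weightedholder}
\Big(\sum_l|F_{J_l}|^2\Big)^q\le H_J^{q-1}\sum_l|F_{J_l}|^{2q}H_{J_l}^{1-q}.
\end{equation}
With the Cauchy--Schwarz inequality this yields, at any level,
\begin{equation}\label{crude}
\Psi_q(J)\lesssim n_i^q\sum_l\Psi_q(J_l).
\end{equation}
We claim that if $i$ is regular and $q$ is an integer with $1\le q\le m_i$, then
\begin{equation}\label{fine}
\Psi_q(J)\lesssim\sum_l\Psi_q(J_l).
\end{equation}

Tile $\bbR^{d+1}$ by translates $Q$ of the parallelepiped with edges $(\eta\Lambda_i)^{-1}P_{ij}\bG_j(s_0)$, $0\le j\le d$. Let $\psi_Q$ be translates of one Schwartz function adapted to this parallelepiped, with $|\psi_Q|\ge1$ on $Q$ and with spectrum in the set where all $v_j(\zeta,s_0)=O(\eta)$. Every point of the spectrum of $\psi_QF_{J_l}$ satisfies \eqref{spectrum} for some $s\in\bar J_l$. By (O2), the spectra of the products $\psi_Q^qF_{J_{l_1}}\cdots F_{J_{l_q}}$ have bounded overlap. So Plancherel's theorem and \eqref{weightedholder} give
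\begin{equation}\label{local}
\int_Q|F_J|^{2q}\lesssim\int|\psi_Q|^{2q}\Big(\sum_l|F_{J_l}|^2\Big)^q
\le\sum_l\int|\psi_Q|^{2q}H_J^{q-1}|F_{J_l}|^{2q}H_{J_l}^{1-q}.
\end{equation}

Suppose that $z'=(x',t')\in Q$ and that $z=(x,t)$ lies in the $r$-fold dilate of $Q$, where $r\ge1$. For any $s\in J$,
\[
z-z'=\sum_{j=0}^dc_j\bG_j(s),\qquad|c_j|\lesssim rP_{ij}/(\eta\Lambda_i).
\]
Thus $\pi_s(z-z')=\sum_{j\ge1}c_jG_j(s)$ with $|c_j|\lesssim r/(\eta U_j)$. The form of $w_s$ then gives $H_J(z)\lesssim r^{2d}H_J(z')$. Regularity implies $\eta\Lambda_i\ge1$, so $|t-t'|=|c_0|\lesssim r$ and $\omega(t')\lesssim r^2\omega(t)$. Multiply \eqref{local} by $\sup_QH_J^{1-q}\omega$ and sum over $Q$. The rapid decay of $\psi_Q$ gives \eqref{fine}.

\medskip
\noindent\emph{Step 6: conclusion.} Let $q$ be $d-1$ or $d$. Put $q_{-1}=q$, $q_L=1$, and
\[
q_i=\max(1,\min(q,m_i))\qquad(0\le i<L).
\]
This sequence is nonincreasing. If $J$ is active of level $i$, then \eqref{FH} and \eqref{mass} give
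\[
\Psi_{q_{i-1}}(J)\lesssim(\nu_*\,n_i\cdots n_{L-1})^{q_{i-1}-q_i}\,\Psi_{q_i}(J).
\]
Alternate this inequality with \eqref{fine} at regular levels and with \eqref{crude} at the others. By \eqref{irregular},
\[
\Psi_q([0,1])\lesssim K^{C\sqrt L}\,\nu_*^{q-1}\prod_in_i^{q-q_i}\prod_{m_i=0}n_i\ \sum_{J\text{ of level }L}\Psi_1(J).
\]
For $J$ of level $L$ and fixed $t$, the Fourier transform of $F_J(\cdot,t)$ is $O(\nu_*\varrho(\xi))$. It vanishes unless $\beta(u(\xi,s))\ne0$ for some $s\in J\cap\Sigma$. Counting level by level, (O1) and \eqref{irregular} show that for each $\xi$ the number of such $J$ is $O(K^{C\sqrt L}\prod_{m_i\le1}n_i)$. Therefore
\[
\Psi_q([0,1])\lesssim K^{C\sqrt L}\,\nu_*^{q+1}\prod_in_i^{e_i}\ \|\varrho\|_2^2,\qquad
e_i=\begin{cases}\max(q-m_i,0),&m_i\ge2,\\ q+1-m_i,&m_i\le1.\end{cases}
\]

If $q=d-1$, then $e_i\le d-m_i$ for every $i$, and \eqref{account} gives
\begin{equation}\label{qa}
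\Psi_{d-1}([0,1])\lesssim K^{C\sqrt L}\lambda^{-1}\|\varrho\|_2^2 .
\end{equation}
If $q=d$, then $e_i=d-m_i$ when $m_i\ge2$ and $e_i=d-m_i+1$ otherwise. Since $\nu_*\le K^{-L}$ and $n_i\le K$, \eqref{account} gives
\begin{equation}\label{qb}
\Psi_d([0,1])\lesssim K^{C\sqrt L}\lambda^{-1}K^{-\#\{i:\,m_i\ge2\}}\|\varrho\|_2^2 .
\end{equation}

It remains to pass to the supremum in $t$. The function $F(x,\cdot)$ has spectrum in $|\tau|\lesssim\lambda$. So, for every $N$,
\[
|F(x,t_0)|^{2q}\lesssim_N\lambda\int|F(x,t)|^{2q}(1+\lambda|t-t_0|)^{-N}dt .
\]
Because of the factor $W_\lambda$, we also have $H(x,t)\lesssim(1+\lambda|t-t_0|)^{d+1}H(x,t_0)$. Hence
\begin{equation}\label{sup}
\int(F^*)^{2q}(H^*)^{1-q}dx\lesssim\lambda\,\Psi_q([0,1]).
\end{equation}
The number of pieces $F$ is $O(K^{C\sqrt L})$, so \eqref{qa} and \eqref{sup} prove (a).

In case (b), our box contains a point $u$ with $|u|\approx\lambda$ and $|u_1|\le2\lambda^{3/4}$. If $i\le L/(16d)$, then all $M_{ij}\ge\lambda^{-1/(8d)}$, and so $\Lambda_i\approx\Lambda_i(u)\gtrsim\lambda^{7/8}$. On the other hand,
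\[
\Lambda_{i0}+\Lambda_{i1}\le1+2\lambda^{3/4}+\eta\Lambda_i .
\]
Thus $m_i\ge2$ for at least $L/(16d)$ values of $i$, and $K^{-\#\{i:\,m_i\ge2\}}\lesssim\lambda^{-1/(16d)}$. Since $H\lesssim1$, (b) follows from \eqref{qb} and \eqref{sup} on adding the pieces.
\end{proof}

\end{document}
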